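\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\title{$K$-Homology of Purely Infinite Simple $C^*$-Algebras\\ with Trivial $K$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\Oo}{{\cal O}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\Kk}{{\cal K}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\C}{{\bf C}}
\newcommand{\id}{{\rm id}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\mx}{\otimes_{\max}}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1.} }
\newcommand{\pf}{\par\smallskip\noindent{\it Proof:} }
\newcommand{\QED}{\ \rule{1.5mm}{3mm}\par\medskip}
\begin{document}
\maketitle

\begin{abstract}
We construct a separable unital purely infinite simple $C^*$-algebra $D$ with $K_*(D)=0$, having both the weak expectation property and the local lifting property, such that $KK^0(D,B)$ and $KK^1(D,B)$ are uncountable for every separable $B$ with $K_*(B)\neq 0$. Thus the Universal Coefficient Theorem fails for $K$-homology, and for every other choice of a second variable that is not $KK$-trivial. We also show that $K$-homology is not half exact, and that some exact purely infinite simple $C^*$-algebra is not a direct limit of algebras with the local lifting property.
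\end{abstract}

\section{Introduction}

In \cite{LP}, Lin and Phillips showed that $K$-theory determines the unital homomorphisms from $\Oo_\infty$ to a purely infinite simple $C^*$-algebra, up to approximate unitary equivalence. From this they classified a family of direct limits. Their argument computes Kasparov groups from the Universal Coefficient Theorem (UCT) of \cite{RS}, that is, from the sequence
\[
0\to\Ext^1_{\Z}(K_*(A),K_{*+1}(B))\to KK^*(A,B)\to\Hom(K_*(A),K_*(B))\to0, \eqno(*)
\]
and it approximates algebras by building blocks with stable relations and finitely generated $K$-theory. Kirchberg and Phillips later classified all separable nuclear purely infinite simple algebras by $KK$-theory; see \cite{Ph,Ga}. Whether $K$-theory suffices depends on the range of validity of $(*)$, which is still unknown. In this paper we find new limits to both the UCT and the use of building blocks.

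Skandalis \cite{Sk1} showed that $(*)$ can fail when $A$ is a reduced group $C^*$-algebra. His argument detects Kasparov classes that are not nuclear, and there are none of these when $B$ is nuclear. We know of no earlier counterexample with $B$ nuclear. The survey \cite[Section 3]{STW} stresses how little is known for a fixed $B$, even for $B=\C$, the case of $K$-homology and of Brown--Douglas--Fillmore theory.

Our main result, Theorem 3.1, gives one purely infinite simple algebra $D$ with $K_*(D)=0$ for which $(*)$ fails for every separable $B$ with $K_*(B)\neq0$. This includes $B=\C$ and $B=\Oo_\infty$. It follows that a separable $B$ satisfies $(*)$ against all separable $A$ only when $B$ is $KK$-equivalent to zero. The algebra $D$ is close to being nuclear. It has the weak expectation property (WEP) and the local lifting property (LLP), so $D\odot D^{\rm op}$ has a unique $C^*$-norm and $\Ext(D)$ is a group. An exact algebra with the WEP is nuclear, so exactness is the only ingredient of nuclearity that $D$ lacks. The method also shows that $KK(-,B)$ is not half exact for any separable $B$ with $K_*(B)\neq0$. That $KK$ is not half exact in general is again due to Skandalis \cite{Sk2}.

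The proof is a counting argument. Suppose that infinitely many independent classes in $K_0(A)$ are all obtained from one class in $K_0(A\otimes C)$, with $C$ separable. Then Kasparov classes take only countably many sequences of values on them, while suitable homomorphisms on $K_0(A)$ take uncountably many. Kazhdan projections supply such classes. These projections were used against exactness by Wassermann \cite{Wa} and by Higson, Lafforgue and Skandalis \cite{HLS}, and against invertibility of extensions by Manuilov and Thomsen \cite{MT}. To obtain the WEP and the LLP together, we adapt the cone method of Pisier \cite{Ps}.

For building blocks, Blackadar \cite{Bl1} asked whether every separable $C^*$-algebra is a direct limit of semiprojective ones. Enders and Shulman \cite{ES} showed that even $C^*(F_n\times F_n)$ is a direct limit of algebras with the lifting property. In Theorem 4.6 we give an exact purely infinite simple algebra that is not a direct limit of algebras with the LLP. We also show that $C^*(SL_3(\Z))$ is not a direct limit of algebras with finitely generated $K$-theory.

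We do not settle the UCT problem for nuclear algebras, nor Blackadar's question itself. We show that a proof of the former must use more than the WEP and the LLP, and that a positive answer to the latter requires semiprojective algebras of a new kind.

Section 1 collects permanence properties and two standard constructions. Section 2 contains the counting argument and the construction of algebras with the WEP and the LLP. The main theorem and its consequences are in Section 3. Section 4 treats direct limits.

\section{Preliminaries}

We first fix notation and recall Kirchberg's descriptions of the WEP and the LLP. We then record how to make an algebra purely infinite and simple, and how to remove its $K$-theory, without losing these properties.

\st{1.1 Notation} We write $\odot$, $\otimes$ and $\mx$ for the algebraic, minimal and maximal tensor products. We let $\Kk$ be the compact operators, $A^+$ the unitization of $A$, $SA=C_0({\bf R})\otimes A$, and $A_\infty=\ell^\infty(A)/c_0(A)$. We put $\Cc=C^*(F_\infty)$. The functor $-\mx Y$ is exact and commutes with direct limits. For $KK$-theory we refer to \cite{Bl2}. We use that $(*)$ is exact when $A$ is separable and of type I \cite{RS}.

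\st{1.2 Definition} Let $Y$ be a $C^*$-algebra. We call $A$ {\em $Y$-nuclear} if the maximal and minimal norms agree on $A\odot Y$.

\medskip
A unital algebra $A$ has the LLP if every unital completely positive map from $A$ to a quotient of a unital $C^*$-algebra has a unital completely positive lift on each finite dimensional operator subsystem. A nonunital algebra has the LLP if its unitization does. We use the following results of Kirchberg \cite{Ki1,Ki2}; see also \cite[Chapter 13]{BO}.
\begin{itemize}
\item[(K1)] $A$ has the WEP if and only if it is $\Cc$-nuclear, and has the LLP if and only if it is $B(\ell^2)$-nuclear.
\item[(K2)] $\Cc$ has the LLP. Injective algebras, such as $B(H)$ and products of matrix algebras, have the WEP.
\item[(K3)] If $A$ has the LLP and $B$ has the WEP, then $A\odot B$ has a unique $C^*$-norm.
\item[(K4)] If $A$ is separable and has the LLP, then $\Ext(A)$ is a group, and so equals $KK^1(A,\C)$.
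\end{itemize}

\st{1.3 Lemma} For fixed $Y$, the class of $Y$-nuclear algebras contains the nuclear algebras and is closed under:
\begin{itemize}
\item[(1)] ideals and retracts;
\item[(2)] extensions;
\item[(3)] tensor products with nuclear algebras;
\item[(4)] closures of increasing unions.
\end{itemize}
Moreover, an algebra with a circle action is $Y$-nuclear if its fixed point algebra is.

\pf If $I$ is an ideal or a retract of $A$, then $I\mx Y\to A\mx Y$ is injective. This gives (1).

For (2), suppose that $I$ and $A/I$ are $Y$-nuclear. An element of the kernel of $A\mx Y\to A\otimes Y$ vanishes in $(A/I)\mx Y=(A/I)\otimes Y$. So it lies in $I\mx Y=I\otimes Y$, which embeds in $A\otimes Y$. Hence it is zero.

Part (3) follows from associativity of the two tensor products. For (4), note that enlarging an algebra can only decrease the maximal norm of a tensor, and does not change its minimal norm.

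Finally, suppose that the circle acts on $A$. The kernel of $A\mx Y\to A\otimes Y$ is an invariant ideal. If it is nonzero, then averaging gives a nonzero fixed element in it. The fixed point algebra of $A\mx Y$ is the closure of $A^{\bf T}\odot Y$. If $A^{\bf T}$ is $Y$-nuclear, the quotient map is isometric on this closure, so the kernel is zero. \QED

\st{1.4 Lemma} Every separable subalgebra of an algebra $W$ with the WEP is contained in a separable subalgebra with the WEP.

\pf Let $V_0\subset W$ be separable. The algebra $W\mx\Cc$ is the direct limit of the algebras $V\mx\Cc$, over separable $V$ with $V_0\subset V\subset W$. So for $x\in V_0\odot\Cc$, the infimum of the norms of $x$ in these algebras is $\|x\|_{\min}$. Apply this to a countable subset of $V_0\odot\Cc$ that is dense in the projective norm. We obtain a separable $V_1\supset V_0$ such that the maximal norm of $V_1\odot\Cc$ restricts to the minimal norm on $V_0\odot\Cc$. Iterate, and take the closure of $\bigcup_nV_n$. \QED

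\st{1.5 Proposition} Every nonzero separable unital $C^*$-algebra $R$ is a unital subalgebra of a separable purely infinite simple $C^*$-algebra $\Oo(R)$ such that:
\begin{itemize}
\item[(1)] the inclusion is a $KK$-equivalence;
\item[(2)] there is a conditional expectation from $\Oo(R)$ onto $R$;
\item[(3)] $\Oo(R)$ is exact if $R$ is;
\item[(4)] $\Oo(R)$ is $Y$-nuclear if $R$ is.
\end{itemize}

\pf Represent $R$ faithfully and unitally on a separable Hilbert space $H$, with no nonzero compact operators in the range. Let $\Oo(R)$ be the Toeplitz--Pimsner algebra of the correspondence $H\otimes R$. Kumjian \cite{Ku} showed that it equals the Cuntz--Pimsner algebra and is purely infinite and simple. Part (1) is Pimsner's theorem \cite[Theorem 4.4]{Pm}. Compression to the first summand $R$ of the Fock module gives (2). Part (3) is the theorem of Dykema and Shlyakhtenko \cite{DS}.

The fixed point algebra of the gauge action is the closure of an increasing union of algebras $B_n$. Here $B_0=R$, and $B_n$ is an extension of $B_{n-1}$ by $\Kk(H^{\otimes n})\otimes R$; see \cite{Pm} or \cite[Section 4.6]{BO}. So (4) follows from Lemma 1.3. \QED

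The next lemma is the geometric resolution used in \cite{RS}.

\st{1.6 Lemma} For every separable $C^*$-algebra $J$ there is an extension
\[
0\longrightarrow S^4J\otimes\Kk\longrightarrow N\longrightarrow X\longrightarrow0
\]
in which $X$ is separable and of type I, and $K_*(N)=0$.

\pf Let $B$ be separable, and choose generating sets for $K_0(B)$ and $K_1(B)$. An element of $K_0(B)=K_1(SB)$ is represented by a homomorphism $C_0({\bf R})\to SB\otimes\Kk$. An element of $K_1(B)$ is represented by a homomorphism $C_0({\bf R})\to B\otimes\Kk$, which we suspend. Placing these maps in orthogonal corners gives a homomorphism $f:F\to SB\otimes\Kk$, where $F$ is a countable direct sum of copies of $C_0({\bf R})$ and $C_0({\bf R}^2)$.

The map $f_*$ is surjective, and it is bijective if the generating sets are bases. The mapping cone $M(B)$ of $f$ is an extension of $F$ by $S^2B\otimes\Kk$. Its $K$-theory is $\ker f_*$, which is free.

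Form $M(J)$, and then form $N=M(M(J))$ using bases. Then $K_*(N)=0$. The quotient of $N$ by the ideal $S^4J\otimes\Kk\otimes\Kk$ is an extension of a commutative algebra by a stabilized commutative algebra. \QED

\section{Uniform sequences}

This section has two parts. We first isolate the kind of sequence in $K_0$ that violates $(*)$, and obtain an example from property (T). We then move the example into an algebra with the WEP and the LLP. For this we show that every separable algebra with the WEP is a quotient of one with both properties.

\st{2.1 Definition} Let $A$ be separable, and let $(e_n)_{n\geq1}$ be a sequence in $K_0(A)$.

The sequence is {\em uniform} if there are a separable $C^*$-algebra $C$, homomorphisms $c_n:C\to M_{d(n)}$, and a class $y\in K_0(A\otimes C)$, such that
\[
(\id\otimes c_n)_*(y)=e_n\quad\hbox{in } K_0(A\otimes M_{d(n)})=K_0(A)
\]
for all $n$.

The sequence is {\em split} if there are homomorphisms $\varphi_m:K_0(A)\to\Z$ with $\varphi_m(e_n)=\delta_{mn}$.

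\st{2.2 Lemma} Let $(e_n)$ be uniform in $K_0(A)$, and let $B$ be separable. Then $(x_*(e_n))_n$ is uniform for every $x\in KK^0(A,B)$. Only countably many sequences arise in this way.

\pf Let $x\otimes1_C\in KK^0(A\otimes C,B\otimes C)$ be the exterior product. By its naturality in $C$,
\[
x_*(e_n)=(\id_B\otimes c_n)_*\big((x\otimes1_C)_*(y)\big).
\]
So the whole sequence is determined by one element of $K_0(B\otimes C)$. This group is countable, because $B\otimes C$ is separable. \QED

In particular, having a split uniform sequence is invariant under $KK$-equivalence.

\st{2.3 Lemma} Let $(e_n)$ be split in $K_0(A)$, and let $G$ be a nonzero abelian group. Then there are uncountably many sequences of the form $(f(e_n))_n$ with $f\in\Hom(K_0(A),G)$.

\pf Enumerate $K_0(A)$ as $g_1,g_2,\dots$, and fix $\gamma\neq0$ in $G$. Partition the positive integers into sets $I_k$ with $k+1$ elements. The $k$ equations
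\[
\sum_{m\in I_k}a_m\varphi_m(g_i)=0,\qquad 1\leq i\leq k,
\]
have an integer solution $(a_m)_{m\in I_k}$ with greatest common divisor $1$. Put $\psi_k=\sum_{m\in I_k}a_m\varphi_m$.

Each $g_i$ is killed by all but finitely many $\psi_k$. So for any set $T$ of positive integers, the formula $f_T(g)=\sum_{k\in T}\psi_k(g)\gamma$ defines a homomorphism. For $n\in I_k$, the value $f_T(e_n)$ is $a_n\gamma$ if $k\in T$ and is $0$ otherwise. Since the greatest common divisor is $1$, some $n\in I_k$ has $a_n\gamma\neq0$. Thus the sequence $(f_T(e_n))_n$ determines $T$. \QED

\st{2.4 Notation} Let $\Gamma=SL_3(\Z)$. It has property (T), so there is a projection $p\in C^*(\Gamma)$ whose image in any unitary representation is the projection onto the invariant vectors. Since $\Gamma$ is infinite and residually finite, it has pairwise inequivalent irreducible representations $\sigma_n:\Gamma\to M_{d(n)}$, for $n\geq1$.

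Let $C\subset\prod_nM_{d(n)}$ be generated by the unitaries $\bar\sigma(g)=(\overline{\sigma_n(g)})_n$, and let $c_n$ be the coordinate maps. Let
\[
P\in C^*(\Gamma)\mx C
\]
be the image of $p$ under the representation $g\mapsto g\otimes\bar\sigma(g)$. Put $P_n=(\id\otimes c_n)(P)$.

For an irreducible representation $\rho$ of $\Gamma$, the operator $(\rho\otimes\id)(P_n)$ is the projection onto the invariant vectors of $\rho\otimes\bar\sigma_n$. By Schur's lemma,
\[
{\rm rank}\,(\rho\otimes\id)(P_n)=
\begin{cases}1&\text{if }\rho\cong\sigma_n,\\ 0&\text{otherwise.}\end{cases}
\eqno(2.1)
\]
So $([P_n])$ is a split uniform sequence in $K_0(C^*(\Gamma))$.

\medskip
Let $\Pp$ be the universal $C^*$-algebra generated by a sequence of contractions $x_1,x_2,\dots$. Every separable $C^*$-algebra is a quotient of $\Pp$. The algebra $\Pp$ has the LLP. Indeed, $\Pp^+$ is a quotient of $\Cc$, so $\Pp$ is a quotient of an ideal of $\Cc$. Lifting the generators to contractions splits this quotient map, and Lemma 1.3(1) applies.

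The following lemma is modelled on the use of cones in \cite{Ps}.

\st{2.5 Lemma} Let $A$ be separable with the WEP, and let $q:\Pp\to A$ be a homomorphism. Let $F\subset\Pp\odot\Cc$ be finite, and let $\varepsilon>0$. Then there are an injective homomorphism $\varphi:\Pp\to\Pp$ and a homomorphism $q':\Pp\to A$ such that $q'\circ\varphi=q$ and
\[
\|(\varphi\otimes\id)(x)\|_{\max}<\|x\|_{\min}+\varepsilon\qquad(x\in F).
\]

\pf By Lemma 1.4, $\Pp$ is contained in a separable algebra $W_0$ with the WEP. Put $W=W_0\oplus A$, and define an injective homomorphism $\iota:\Pp\to W$ by $\iota(x)=(x,q(x))$. Choose a surjection $r:\Pp\to W$, and let $q'$ be its second coordinate.

Choose contractions $\tilde x_j\in\Pp$ with $r(\tilde x_j)=\iota(x_j)$. Let $(h_n)$ be an approximate identity of $\ker r$ that is quasicentral in $\Pp$. Define homomorphisms $\varphi_n:\Pp\to\Pp$ by
\[
\varphi_n(x_j)=(1-h_n)\tilde x_j .
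\]
Then $r\circ\varphi_n=\iota$. So $\varphi_n$ is injective and $q'\circ\varphi_n=q$.

The element $k=(1-h_n)_n$ of $(\Pp^+)_\infty$ commutes with $\Pp$ and annihilates $\ker r$. Hence there is a homomorphism
\[
\Theta:C_0((0,1])\otimes W\to\Pp_\infty,\qquad \Theta(f\otimes r(x))=f(k)x .
\]
Define $\gamma:\Pp\to C_0((0,1])\otimes W$ by $\gamma(x_j)(t)=t\,\iota(x_j)$. Checking on generators, we see that the homomorphism $\Pp\to\Pp_\infty$ induced by $(\varphi_n)$ is $\Theta\circ\gamma$.

Since $C_0((0,1])\otimes W$ has the WEP, we have homomorphisms
\[
\Pp\otimes\Cc\longrightarrow\big(C_0((0,1])\otimes W\big)\mx\Cc
\longrightarrow\Pp_\infty\mx\Cc\longrightarrow(\Pp\mx\Cc)_\infty .
\]
The composite sends $x\in\Pp\odot\Cc$ to the class of $((\varphi_n\otimes\id)(x))_n$. Therefore
\[
\limsup_n\|(\varphi_n\otimes\id)(x)\|_{\max}\leq\|x\|_{\min}.
\]
Take $\varphi=\varphi_n$ with $n$ large. \QED

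\st{2.6 Proposition} Every separable $C^*$-algebra $A$ with the WEP is a quotient of a separable $C^*$-algebra with the WEP and the LLP.

\pf Let $\Pp_1,\Pp_2,\dots$ be copies of $\Pp$. In each $\Pp_j\odot\Cc$ fix a sequence that is dense in the projective norm. Start with a surjection $q_1:\Pp_1\to A$.

Use Lemma 2.5 repeatedly to obtain injective maps $\Pp_k\to\Pp_{k+1}$ and compatible maps $q_k:\Pp_k\to A$. At step $k$ take $\varepsilon=1/k$, and let $F$ consist of the images of the first $k$ terms of the sequences chosen for $\Pp_1,\dots,\Pp_k$.

Let $L$ be the direct limit. The maps $q_k$ give a surjection $L\to A$, and $L$ has the LLP by Lemma 1.3(4). The maximal and minimal norms of $L\odot\Cc$ agree on all the chosen tensors, whose union is dense in the projective norm. So $L$ has the WEP. \QED

\st{2.7 Proposition} There is a separable $C^*$-algebra $J$ with the WEP and the LLP such that $K_0(J)$ contains a split uniform sequence.

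\pf By Lemma 1.4, there is a separable algebra $A\subset\prod_nM_{d(n)}$ with the WEP that contains all the unitaries $(\sigma_n(g))_n$. Let $y\in K_0(A\mx C)$ and $e_n\in K_0(A)$ be the images of $[P]$ and $[P_n]$. By (2.1), the coordinate maps of $A$ show that $(e_n)$ is split.

Let $q:L\to A$ be as in Proposition 2.6. The map $f\mapsto q(f(1))$ gives an extension
\[
0\longrightarrow J_0\longrightarrow C_0((0,1],L)\longrightarrow A\longrightarrow0 .
\]
By Lemma 1.3, $J=SJ_0$ has the WEP and the LLP. The middle algebra is contractible, so the boundary map $\partial:K_0(A)\to K_1(J_0)=K_0(J)$ is an isomorphism. Hence $(\partial e_n)$ is split.

The extension stays exact after applying $-\mx C$. Apply its boundary map to $y$, and then pass to the minimal tensor product. This gives a class in $K_0(J\otimes C)$. By naturality of boundary maps, $\id\otimes c_n$ sends it to $\partial e_n$. So $(\partial e_n)$ is uniform. \QED

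\section{Kasparov groups}

We now prove the main theorem. We deduce from it the list of second variables for which the UCT always holds, and consequences for embeddings in the Calkin algebra and for the K\"unneth formula. The section ends with the failure of excision.

\st{3.1 Theorem} There is a separable unital purely infinite simple $C^*$-algebra $D$ such that:
\begin{itemize}
\item[(1)] $D$ has the WEP and the LLP, and $D\cong D\otimes\Oo_\infty$;
\item[(2)] $K_0(D)=K_1(D)=0$;
\item[(3)] $KK^0(D,B)$ and $KK^1(D,B)$ are uncountable for every separable $C^*$-algebra $B$ with $K_*(B)\neq0$.
\end{itemize}

\pf Take $J$ from Proposition 2.7, and put $J'=S^4J\otimes\Kk$. Then $K_0(J')$ has a split uniform sequence $(e_n)$. Let
\[
0\longrightarrow J'\longrightarrow N\longrightarrow X\longrightarrow0
\]
be the extension of Lemma 1.6. By Lemma 1.3, $N$ has the WEP and the LLP.

Since $X$ is nuclear, the extension is semisplit. It therefore has a class $\beta\in KK^1(X,J')$, and for separable $B$ there is an exact sequence
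\[
KK^0(J',B)\stackrel{\beta\times-}{\longrightarrow}KK^1(X,B)\longrightarrow KK^1(N,B).
\]
Since $K_*(N)=0$, the map $\beta_*:K_1(X)\to K_0(J')$ is an isomorphism.

Suppose that $K_0(B)\neq0$. Define a homomorphism
\[
\Phi:KK^1(X,B)\to\prod_nK_0(B),\qquad \Phi(w)=\big(w_*(\beta_*^{-1}(e_n))\big)_n .
\]
By the UCT for $X$, every homomorphism $K_1(X)\to K_0(B)$ has the form $w_*$. So the range of $\Phi$ is uncountable, by Lemma 2.3. On the other hand, $\Phi(\beta\times x)=(x_*(e_n))_n$ takes only countably many values, by Lemma 2.2. Hence the cokernel of $\beta\times-$ is uncountable, and so is $KK^1(N,B)$.

If $K_1(B)\neq0$, the same argument applied to $SB$ shows that $KK^0(N,B)$ is uncountable. Thus $N'=N\oplus SN$ satisfies (2) and (3), and has the WEP and the LLP.

It remains to improve $N'$ within its $KK$-equivalence class. Let $Q$ be the corner of $\Oo_\infty$ defined by a nonzero projection whose class in $K_0$ is zero. Then $Q$ is $KK$-equivalent to $\C$ and contains a unital copy of $\Oo_2$. Put
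\[
R=N'\otimes Q+1\otimes\Oo_2\subset(N')^+\otimes Q .
\]
This is a unital algebra, and is a split extension of $\Oo_2$ by $N'\otimes Q$. So $R$ is $KK$-equivalent to $N'$, and has the WEP and the LLP. By Proposition 1.5 and Lemma 1.3(3), the algebra $D=\Oo(R)\otimes\Oo_\infty$ has all the required properties. \QED

The algebra $D$ is not exact, since it contains $C_0({\bf R})\otimes\Pp$. The first half of the proof applies to any separable algebra with a split uniform sequence. A nuclear algebra with such a sequence would therefore be a counterexample to the nuclear UCT problem. We do not know whether one exists.

\st{3.2 Corollary} Let $B$ be a separable $C^*$-algebra. The sequence $(*)$ is exact for all separable $A$ if and only if $B$ is $KK$-equivalent to zero.

\pf If $B$ is $KK$-equivalent to zero, all three groups vanish. Conversely, taking $A=D$ in $(*)$ gives $KK^*(D,B)=0$. So $K_*(B)=0$ by Theorem 3.1. Taking $A=B$ now gives $KK^0(B,B)=0$. \QED

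\st{3.3 Corollary} Although $K_*(D)=0$, the Brown--Douglas--Fillmore semigroup $\Ext(D)$ is an uncountable group. The algebra $D$ has uncountably many unital embeddings in the Calkin algebra, no two of them unitarily equivalent.

\pf The first statement follows from (K4) and Theorem 3.1 with $B=\C$. Each class in $\Ext(D)$ is represented by a nonzero homomorphism to the Calkin algebra, which is injective because $D$ is simple. Every nonzero projection in the Calkin algebra is equivalent to $1$, so the representative can be taken unital. Unitarily equivalent homomorphisms have the same class. \QED

\st{3.4 Corollary} There is a separable $C^*$-algebra $C'$ such that $D\odot C'$ has a unique $C^*$-norm and $K_*(D\otimes C')\neq0$.

\pf Let $C'\subset\prod_nM_{d(n)}$ be a separable algebra with the WEP that contains $C$. The norm is unique by (K3). Use the notation of the proof of Theorem 3.1. The $e_n$ are obtained from one class $y\in K_0(J'\otimes C')$ by the coordinate maps of $C'$.

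Suppose that $K_*(D\otimes C')=0$. Then $K_*(N\otimes C')=0$, so $y=(\beta\otimes1)_*(y')$ for some $y'\in K_1(X\otimes C')$. By the K\"unneth formula for $X$ \cite[Section 23]{Bl2}, some nonzero multiple $ky'$ is a finite sum of products of elements of $K_*(X)$ and $K_*(C')$. Applying the coordinate maps, we find that all the $ke_n$ lie in one finitely generated group. This is impossible for a split sequence. \QED

\st{3.5 Theorem} Let $B$ be separable with $K_*(B)\neq0$. Then $KK^0(-,B)$ is not half exact on separable $C^*$-algebras. In particular, $K$-homology is not half exact.

\pf It is enough to treat the case $K_0(B)\neq0$. The other case follows by replacing $B$ with $SB$ and suspending the extension constructed below.

Put $A=C^*(\Gamma)$, and let $I_n\subset A$ be the ideal generated by the matrix entries of $P_n$. By (2.1), $\sigma_n$ is the only irreducible representation that does not vanish on $I_n$. So $I_n\cong M_{d(n)}$, these ideals are mutually orthogonal, and $[P_n]$ generates $K_0(I_n)$. Let $I=\bigoplus_nI_n$. Evaluation on the classes $[P_n]$ identifies $KK^0(I,B)$ with the uncountable group $\prod_nK_0(B)$.

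Let $\pi:A\to A/I$ be the quotient map. Let
\[
M=\{(a,g)\in A\oplus C_0([0,1),A/I):g(0)=\pi(a)\}
\]
be its mapping cone, and define $j:I\to M$ by $j(a)=(a,0)$. The extension $0\to S(A/I)\to M\to A\to0$ is semisplit, so $M\otimes C$ is the mapping cone of $\pi\otimes\id_C$.

Let $P'$ be the image of $P$ in $A\otimes C$. The maps $\id\otimes c_n$ separate the points of the minimal tensor product $(A/I)\otimes C$, and each of them kills $(\pi\otimes\id)(P')$. Hence $(\pi\otimes\id)(P')=0$, and $(P',0)$ is a projection in $M\otimes C$. It shows that $(j_*[P_n])$ is uniform in $K_0(M)$. By Lemma 2.2, the map
\[
j^*:KK^0(M,B)\to KK^0(I,B)
\]
has countable range. So it is not surjective.

Now let $Z=\{f\in C([0,1],A):f(1)\in I\}$. The inclusion of $I$ in $Z$ as the constant functions is a homotopy equivalence. The map $f\mapsto(f(0),\pi\circ f)$ extends $j$, and gives an extension
\[
0\longrightarrow C_0((0,1],I)\longrightarrow Z\longrightarrow M\longrightarrow0 .
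\]
The ideal is contractible. Half exactness would therefore make $KK^0(M,B)\to KK^0(Z,B)$ surjective, and with it $j^*$. \QED

\section{Direct limits}

Here we give two obstructions to writing an algebra as a direct limit of good building blocks. The first is immediate from Section 2. The second uses finite dimensional representations whose central characters tend to $1$, as in the work of Ioana, Spaas and Wiersma \cite{ISW} on the LLP for full group algebras; see also \cite{Th}. We add an endomorphism that squares the central character, so that the obstruction survives when the group relations hold only approximately. Conjugating a Kazhdan subgroup into itself is a device we recall from recent work on nonapproximable groups, and we do not claim it as new.

All direct limits are sequential, and the connecting maps are arbitrary.

\st{4.1 Proposition} If $C^*(SL_3(\Z))$ is the direct limit of algebras $A_k$, then $K_0(A_k)$ has infinite rank for all large $k$.

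\pf For large $k$, the class $[P]$ comes from $K_0(A_k\mx C)$. Applying the maps $\id\otimes c_n$, we see that every $[P_n]$ comes from $K_0(A_k)$. These classes are independent by (2.1). \QED

\st{4.2 Notation} Let $\Lambda\subset SL_5(\Z)$ be the group of matrices
\[
\begin{pmatrix}1&v&c\\0&g&w\\0&0&1\end{pmatrix},
\]
where $g\in SL_3(\Z)$, $v$ is a row, $w$ is a column, and $c\in\Z$. Let $z$ be the central element with $g=1$, $v=0$, $w=0$ and $c=1$. Put $\Lambda_0=\Lambda/\langle z\rangle$, and write $\dot s$ for the image of $s\in\Lambda$.

Conjugation by ${\rm diag}(2,1,1,1,1)$ is an endomorphism $\alpha$ of $\Lambda$ with $\alpha(z)=z^2$. It induces an injective endomorphism of $\Lambda_0$. Let
\[
G=\big(\Z[1/2]^3\oplus\Z^3\big)\rtimes\big(SL_3(\Z)\times\Z\big)
\]
be the corresponding ascending HNN extension. Thus $G$ contains $\Lambda_0$ and an element $t$ such that $t\dot st^{-1}$ is the image of $\alpha(s)$ for all $s\in\Lambda$. The group $G$ is an extension of exact groups, and so is exact.

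\st{4.3 Lemma} The group $\Lambda$ has property (T).

\pf The subgroups $\Lambda_1=\{w=0,\ c=0\}$ and $\Lambda_2=\{v=0,\ c=0\}$ are isomorphic to $\Z^3\rtimes SL_3(\Z)$, which has property (T) \cite[Section 1.7]{BHV}. Every power of $z$ is the commutator of an element of $\Lambda_1$ and an element of $\Lambda_2$. Also $\Lambda=\langle z\rangle\Lambda_1\Lambda_2$. So every element of $\Lambda$ is a product of six elements of $\Lambda_1\cup\Lambda_2$.

We conclude by bounded generation, as in \cite{Sh}. A unit vector that is sufficiently invariant under finite generating sets of $\Lambda_1$ and $\Lambda_2$ is moved by less than $1/12$ by all their elements. It is then moved by less than $1/2$ by all of $\Lambda$. The element of least norm in the closed convex hull of its orbit is a nonzero invariant vector. \QED

Fix a finite symmetric generating set $\Sigma$ of $\Lambda$ containing $z$. For a map $w$ from $\Lambda$ to the unitary group of a $C^*$-algebra, put
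\[
\Delta_w=\sum_{s\in\Sigma}(1-w(s))^*(1-w(s)).
\]
By property (T), there is $\kappa>0$ such that the spectrum of $\Delta_w$ lies in $\{0\}\cup[\kappa,\infty)$ whenever $w$ is a homomorphism. We call a unitary valued map $w$ on a group {\em $(F,\delta)$-multiplicative} if $w(1)=1$ and $\|w(gh)-w(g)w(h)\|<\delta$ for all $g,h\in F$.

\st{4.4 Lemma} For $0<\eta<\kappa/2$ there are a finite set $F\subset\Lambda$ and $\delta>0$ such that the spectrum of $\Delta_w$ misses $[\eta,\kappa/2]$ for every $(F,\delta)$-multiplicative map $w$.

\pf Otherwise there are asymptotically multiplicative maps $w_n:\Lambda\to U(A_n)$, and numbers $\mu_n$ in the spectrum of $\Delta_{w_n}$ converging to some $\mu\in[\eta,\kappa/2]$. The $w_n$ define a homomorphism $w$ from $\Lambda$ to the unitary group of $\prod A_n/\bigoplus A_n$. The number $\mu$ lies in the spectrum of $\Delta_w$, contradicting the choice of $\kappa$. \QED

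Let $L(\Lambda_0)$ be the group von Neumann algebra, with canonical unitaries $\lambda(\dot s)$.

\st{4.5 Proposition} There are a finite set $F\subset G$ and $\delta>0$ with the following property. Let $A$ be a unital $C^*$-algebra. Suppose that there are an $(F,\delta)$-multiplicative map $u:G\to U(A)$ and a unital completely positive map $\psi:A\to L(\Lambda_0)$ such that
\[
\|\psi(u(\dot s))-\lambda(\dot s)\|<\delta\qquad(s\in\Sigma).
\]
Then $A$ does not have the LLP.

\pf For each $s\in\Sigma$, fix an expression $\alpha(s)=s_1\cdots s_\ell$ with $s_i\in\Sigma$. Let $L$ bound the lengths $\ell$. Choose $0<\eta<1$ with
\[
|\Sigma|(L+1)^2\eta<\kappa/2 .
\]
For a unitary representation $\rho:\Lambda\to M_d$, define
\[
w_\rho(s)=u(\dot s)\otimes\overline{\rho(s)}\in A\otimes M_d .
\]
The multiplicative defects of $w_\rho$ have the same norms as those of $u$. So we can choose $F$ and $\delta$, independently of $A$, $u$ and $\rho$, such that:
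\begin{itemize}
\item[(a)] the spectrum of $\Delta_{w_\rho}$ misses $[\eta,\kappa/2]$ for every $\rho$;
\item[(b)] $\|u(t)u(\dot s)u(t)^*-u(\dot s_1)\cdots u(\dot s_\ell)\|<\sqrt\eta$ for each $s\in\Sigma$;
\item[(c)] $2|\Sigma|\delta<\kappa/2$.
\end{itemize}
Here (a) comes from Lemma 4.4, and (b) from the relation $t\dot st^{-1}=\dot s_1\cdots\dot s_\ell$ in $G$.

Say that $\rho$ {\em occurs} if the spectrum of $\Delta_{w_\rho}$ meets $[0,\kappa/2]$. We show that a representation on which $z$ acts by a scalar $\zeta\neq1$ never occurs. We then show that the LLP would force such a representation to occur.

Represent $A$ faithfully and unitally on $H$, and suppose that $\rho$ occurs. By (a), there is a unit vector $\xi\in H\otimes\C^d$ with
\[
\|w_\rho(s)\xi-\xi\|<\sqrt\eta\qquad(s\in\Sigma). \eqno(4.1)
\]
Put $T=u(t)\otimes1$. By (b), the operator $Tw_{\rho\circ\alpha}(s)T^*$ is within $\sqrt\eta$ of $w_\rho(s_1)\cdots w_\rho(s_\ell)$. Therefore $w_{\rho\circ\alpha}(s)$ moves $T^*\xi$ by at most $(L+1)\sqrt\eta$. By the choice of $\eta$, the representation $\rho\circ\alpha$ occurs. Inductively, $\rho\circ\alpha^k$ occurs for every $k\geq0$.

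If $\rho(z)=\zeta1$, then $w_\rho(z)=\bar\zeta1$, so (4.1) gives $|\zeta-1|<1$. Applying this to $\rho\circ\alpha^k$ gives $|\zeta^{2^k}-1|<1$ for all $k\geq0$. This forces $\zeta=1$.

For $m\geq2$, consider the regular representation of the image of $\Lambda$ in $SL_5(\Z/m\Z)$. Let $\rho_m:\Lambda\to M_{r(m)}$ be the subrepresentation on which $z$ acts as $e^{2\pi i/m}$. By what we have just proved, no $\rho_m$ occurs.

The normalized trace $\tr(\rho_m(g))$ equals $e^{2\pi ic/m}$ if $g\equiv z^c$ modulo $m$, and equals $0$ if $g$ is not congruent to a power of $z$. As $m\to\infty$, it tends to $1$ for $g\in\langle z\rangle$ and to $0$ for all other $g$. Fix a free ultrafilter $\omega$. Then $\lambda(\dot g)\mapsto(\rho_m(g))_m$ extends to a trace preserving embedding of $L(\Lambda_0)$ in the tracial ultraproduct $\prod_\omega M_{r(m)}$. This ultraproduct is a quotient of $\prod_mM_{r(m)}$.

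Suppose that $A$ has the LLP. Lift $\psi$ on the operator system spanned by $1$ and the elements $u(\dot s)$ and $u(\dot s)^*$, for $s\in\Sigma$. By Arveson's extension theorem, the coordinates of the lift extend to unital completely positive maps $\psi_m:A\to M_{r(m)}$. They satisfy
\[
\lim_{m\to\omega}{\rm Re}\,\tr\big(\psi_m(u(\dot s))\rho_m(s)^*\big)>1-\delta\qquad(s\in\Sigma).
\]
The formula $a\otimes\bar b\mapsto\tr(\psi_m(a)b^*)$ defines a state on $A\otimes M_{r(m)}$, namely $\psi_m\otimes\id$ followed by the maximally entangled vector state. For some $m$, its value on $\Delta_{w_{\rho_m}}$ is less than $2|\Sigma|\delta$. By (c), $\rho_m$ occurs. This is a contradiction. \QED

\st{4.6 Theorem} Neither $C_r^*(G)$ nor $\Oo(C_r^*(G))$ is a direct limit of $C^*$-algebras with the LLP. The latter algebra is separable, unital, exact, purely infinite and simple.

\pf The last statement follows from Proposition 1.5 and the exactness of $G$. Let $A$ be either algebra. In both cases there is a conditional expectation $E:A\to C_r^*(\Lambda_0)$.

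Suppose that $A$ is the direct limit of algebras $A_k$ with the LLP. Then $A^+=A\oplus\C$ is the direct limit of the $A_k^+$, and $g\mapsto(\lambda(g),1)$ is a homomorphism from $G$ to $U(A^+)$. Let $F$ and $\delta$ be as in Proposition 4.5.

For $g$ in the finite set $F\cup F^2\cup\dot\Sigma$, choose a unitary $u(g)$ in a common $A_k^+$ whose image is within $\delta/4$ of $(\lambda(g),1)$. Take $u(1)=1$, and put $u(g)=1$ for all remaining $g$. The image of $u$ in $A^+$ is $(F,\delta)$-multiplicative. After increasing $k$, so is $u$.

Let $\psi$ be the composite of $A_k^+\to A^+\to A$ with $E$. By Proposition 4.5, $A_k^+$ does not have the LLP, a contradiction. \QED

\st{4.7 Corollary} If every separable $C^*$-algebra is a direct limit of semiprojective $C^*$-algebras, then some semiprojective $C^*$-algebra fails the LLP, and some semiprojective $C^*$-algebra has a $K_0$-group of infinite rank.

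\pf Apply Theorem 4.6 and Proposition 4.1. \QED

\begin{thebibliography}{99}

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, {\it Kazhdan's Property (T)}, Cambridge Univ. Press, 2008.

\bibitem{Bl1} B. Blackadar, {\it Shape theory for $C^*$-algebras}, Math. Scand. {\bf 56} (1985).

\bibitem{Bl2} B. Blackadar, {\it $K$-Theory for Operator Algebras}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem{BO} N. P. Brown and N. Ozawa, {\it $C^*$-Algebras and Finite-Dimensional Approximations}, Amer. Math. Soc., 2008.

\bibitem{DS} K. Dykema and D. Shlyakhtenko, {\it Exactness of Cuntz--Pimsner $C^*$-algebras}, Proc. Edinburgh Math. Soc. {\bf 44} (2001).

\bibitem{ES} D. Enders and T. Shulman, {\it On the (local) lifting property}, preprint, 2024.

\bibitem{Ga} J. Gabe, {\it Classification of $\Oo_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. {\bf 293} (2024).

\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, {\it Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. {\bf 12} (2002).

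\bibitem{ISW} A. Ioana, P. Spaas and M. Wiersma, {\it Cohomological obstructions to lifting properties for full $C^*$-algebras of property (T) groups}, Geom. Funct. Anal. {\bf 30} (2020).

\bibitem{Ki1} E. Kirchberg, {\it On non-semisplit extensions, tensor products and exactness of group $C^*$-algebras}, Invent. Math. {\bf 112} (1993).

\bibitem{Ki2} E. Kirchberg, {\it Commutants of unitaries in UHF algebras and functorial properties of exactness}, J. reine angew. Math. {\bf 452} (1994).

\bibitem{Ku} A. Kumjian, {\it On certain Cuntz--Pimsner algebras}, Pacific J. Math. {\bf 217} (2004).

\bibitem{LP} H. Lin and N. C. Phillips, {\it Approximate unitary equivalence of homomorphisms from $\Oo_\infty$}, J. reine angew. Math. {\bf 464} (1995).

\bibitem{MT} V. Manuilov and K. Thomsen, {\it On the lack of inverses to $C^*$-extensions related to property T groups}, Canad. Math. Bull. {\bf 50} (2007).

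\bibitem{Ph} N. C. Phillips, {\it A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. {\bf 5} (2000).

\bibitem{Pm} M. Pimsner, {\it A class of $C^*$-algebras generalizing both Cuntz--Krieger algebras and crossed products by $\Z$}, Fields Inst. Commun. {\bf 12} (1997).

\bibitem{Ps} G. Pisier, {\it A non-nuclear $C^*$-algebra with the weak expectation property and the local lifting property}, Invent. Math. {\bf 222} (2020).

\bibitem{RS} J. Rosenberg and C. Schochet, {\it The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor}, Duke Math. J. {\bf 55} (1987).

\bibitem{STW} C. Schafhauser, A. Tikuisis and S. White, {\it Nuclear $C^*$-algebras: 99 problems}, arXiv:2506.10902.

\bibitem{Sh} Y. Shalom, {\it Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES {\bf 90} (1999).

\bibitem{Sk1} G. Skandalis, {\it Une notion de nucl\'earit\'e en $K$-th\'eorie (d'apr\`es J. Cuntz)}, $K$-Theory {\bf 1} (1988).

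\bibitem{Sk2} G. Skandalis, {\it Le bifoncteur de Kasparov n'est pas exact}, C. R. Acad. Sci. Paris S\'er. I {\bf 313} (1991).

\bibitem{Th} A. Thom, {\it Examples of hyperlinear groups without factorization property}, Groups Geom. Dyn. {\bf 4} (2010).

\bibitem{Wa} S. Wassermann, {\it $C^*$-algebras associated with groups with Kazhdan's property T}, Ann. of Math. {\bf 134} (1991).

\end{thebibliography}
\end{document}
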